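\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title[The exact order of the $n$-th order large sieve]{The exact order of the large sieve\\ for characters of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$. We determine the best constant in the large sieve for $n$-th order Hecke characters, up to a bounded factor, over any number field containing the $n$-th roots of unity. For all $A,B\ge1$ it has order $A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}$. This proves a conjecture of de Faveri, Dunn, and Hoffstein, and removes the factors $(AB)^{\pm\eps}$ from the known upper and lower bounds, including the cubic ones. Away from the transition ranges we obtain an asymptotic formula with an explicit Euler product.
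\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field containing the $n$-th roots of unity. Consider the matrix of $n$-th power residue symbols whose rows and columns are indexed by the squarefree ideals of norm at most $A$ and at most $B$. The square $\Xi_n(A,B)$ of its operator norm is the best constant in the large sieve inequality for $n$-th order characters. A single row or column gives $\Xi_n(A,B)\gg A+B$, and any excess over $A+B$ measures a failure of orthogonality.

For $n=2$ and $K=\Q$, Heath-Brown \cite{HB95} showed that the excess is at most $(AB)^\eps$. Jiang, Lau, and Tang \cite{JLT} recently removed this factor on dyadic ranges. They also announce that it cannot be removed on initial segments, where the order at $A=B$ is $A\sqrt{\log A}$.

For $n\ge3$, the bound $\Xi_n(A,B)\ll(AB)^\eps(A+B+(AB)^{2/3})$ is due to Heath-Brown \cite{HB00} in the cubic case and to Blomer, Goldmakher, and Louvel \cite{BGL} in general. Dunn and Radziwi{\l}{\l} \cite{DR} showed under GRH that the cubic bound is sharp up to $(AB)^\eps$. Write
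\[
\mathcal M_n(A,B):=A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
\]
De Faveri, Dunn, and Hoffstein \cite{DDH} proved unconditionally that $\Xi_n\gg(AB)^{-\eps}\mathcal M_n$ for $n\in\{3,4\}$ and $K=\Q(\zeta_n)$, and conjectured that $\Xi_n=(AB)^{o(1)}\mathcal M_n$ for all $n\ge 3$ and all $K$. De Faveri \cite{dF} then proved $\Xi_n\ll(AB)^\eps\mathcal M_n$ in general. Xu and Sang \cite{XS} obtained $\Xi_6\gg(AB)^{-\eps}\mathcal M_6$ over $\Q(\zeta_3)$.

\subsection{Results}
From now on $n\ge3$. Fix a finite set $S$ of finite places of $K$, containing those above $n$, such that the ring $\OO_S$ of $S$-integers is principal. Let $I$ be the set of non-zero integral ideals coprime to $S$, and write $|a|$ for the norm of $a\in I$.

Fix generators $x_b$ of $b\OO_S$, for $b\in I$, with two properties. First, $x_{bc}=x_bx_c$. Second, the image $[b]$ of $x_b$ in $\prod_{v\in S}K_v^\times/K_v^{\times n}$ depends only on the class of $b$ in a fixed ray class group with modulus supported on $S$. Put
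\[
\chi_b(a):=\Big(\frac{x_b}{a}\Big)_n\qquad(a,b\in I),
\]
which is zero if $(a,b)\ne1$. For every $K$ and $S$, the Hecke characters of Friedberg, Hoffstein, and Lieman \cite{FHL} have this form (see \cite[\S2]{dF}). Define
\[
\Xi_n(A,B):=\sup_{\|\beta\|=1}\sum_{|a|\le A}\mu^2(a)\Big|\sum_{|b|\le B}\mu^2(b)\beta_b\chi_b(a)\Big|^2,
\]
where $\|\cdot\|$ is the $\ell^2$-norm. Define $\Theta_n(A,B)\ge\Xi_n(A,B)$ in the same way, with $a$ and $b$ running over $n$-th power free ideals. (The matrix in \cite{BGL,dF} is the transpose of ours.)

By cubic and quartic reciprocity, the two norms studied in \cite{DDH} are special cases. For $\Xi_3$, take $K=\Q(\zeta_3)$, $S=\{(\sqrt{-3})\}$ and $x_b\equiv1\pmod 3$. For $\Xi_4$, take $K=\Q(i)$, $S=\{(1+i)\}$ and $x_b\equiv(-1)^{(|b|-1)/4}\pmod{(1+i)^3}$.

\begin{theorem}[Exact order]\label{thm:order}
For all $A,B\ge1$,
\[
\Xi_n(A,B)\asymp\Theta_n(A,B)\asymp A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
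\]
The implied constants depend only on $n$, $K$, $S$ and the generators $x_b$.
\end{theorem}

In most ranges we also find the constant. Let $\zeta^S(s):=\sum_{a\in I}|a|^{-s}$, and let $\kappa$ be its residue at $s=1$. For primes $p\in I$ put
\[
\rho_p:=\frac{1+\sqrt{1+4/|p|}}2,\qquad \lambda_p:=\Big(1-\frac1{|p|}\Big)^2\rho_p^2=1+O(|p|^{-2}).
\]

\begin{theorem}[Asymptotic formulas]\label{thm:asymp}\leavevmode
\begin{enumerate}
\item[(i)] If $A/B\to\infty$ and $B^2/A\to\infty$, then
\[
\Xi_n(A,B)\sim\mathfrak C\,A^{1-1/n}B^{2/n},\qquad \mathfrak C:=\frac{n\kappa^2}{2(n-1)}\,\lambda_S\prod_{p\in I}\lambda_p.
\]
Here $\lambda_S>0$ is the norm of a finite matrix of local gamma factors, defined after \eqref{eq:Gamma}.
\item[(ii)] If $B\ge1$ and $A/B^2\to\infty$, then $\Xi_n(A,B)\sim\kappa A/\zeta^S(2)$.
\end{enumerate}
\end{theorem}

The ranges with $B>A$ follow by symmetry (Remark \ref{rem:transpose}). We do not obtain an asymptotic formula when $A\asymp B$, $A\asymp B^2$ or $B\asymp A^2$. There we prove only the order of magnitude.

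\begin{corollary}[The cubic constant]\label{cor:cubic}
For the cubic family above, if $A/B\to\infty$ and $B^2/A\to\infty$, then
\[
\Xi_3(A,B)=\Xi_3(B,A)\sim\frac{\pi^2}{27}\Big(\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}\Big)^2\prod_{p\nmid 3}\lambda_p\cdot(AB)^{2/3}.
\]
\end{corollary}

The quantity in parentheses is the constant that governs the bias of cubic Gauss sums \cite{DR}.

\subsection{Discussion of the proof}
Let $A\ge B$. As in Heath-Brown's work, we complete the sum over $a$ and apply Poisson summation, which gives a dual sum of length $B^2/A$. Following de Faveri \cite{dF}, we remove $n$-th powers from the dual variable and bound the rest by $\Theta_n$ itself. Suppose that $\Theta_n(A,B)\le O(A)+HA^{1-1/n}B^{2/n}$ whenever $A\ge TB$. Formally this procedure returns $H\ll1+HT^{-1/n}$, which bounds $H$ if $T$ is a large constant. To use this contraction we must not lose more than a constant, whereas the usual treatment of common factors loses a divisor function.

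Two devices prevent this loss. The first is the self-dual local factor $\one_{p\nmid a}+|p|\one_{p^2\mid a}$, introduced in the quadratic case by Jiang, Lau, and Tang \cite{JLT}. It removes all coprimality conditions between squarefree columns, but for $n\ge3$ it leaves us with the unbounded weight $\sum_{d\mid b}|d|^{-2/n}$. The second, in Lemma \ref{lem:dual}, disposes of this weight. We spread each coefficient over its divisors of norm at most $|d|$, which gains a factor comparable to the number of such divisors.

Once the upper bound has no loss, the dual form can be approximated by a tensor product of finite matrices. This gives Theorem \ref{thm:asymp}, and with it the lower bound. The extremal sequences are weighted Gauss sums, as in \cite{DR,DDH}. Poisson summation was applied to such sequences for $n=6$ in \cite{XS}, where large sieve upper bounds also serve to remove non-squarefree rows. We use neither metaplectic forms nor any earlier large sieve for characters of fixed order.

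\section{Notation and preliminaries}

\subsection{Conventions}
Sums over ideals run over $I$. The letter $p$ denotes a prime in $I$, and $d$ \emph{always} denotes a squarefree ideal. We write $k=k_0u^n$ with $k_0$ free of $n$-th powers. The squarefull part of $b$ is the product of the $p^{\ord_p b}$ with $\ord_pb\ge2$. There are $O(x^{1/2})$ squarefull ideals of norm at most $x$. The number of divisors of $c$ is $\tau(c)$. We drop the index $n$ from $\Xi_n$ and $\Theta_n$. Implied constants may depend on the data in Theorem \ref{thm:order} and on $\eps$.

\subsection{Reciprocity}
We normalize the Hilbert symbols \cite[Exercise 2]{CF} so that $(x,x')_p=(x/p)_n^{\ord_px'}$ when $x$ is a unit at $p$. Put $(\cdot,\cdot)_S:=\prod_{v\in S}(\cdot,\cdot)_v$, and let $\Omega$ be the finite group of all classes $[b]$. Since $K$ is totally complex, the product formula gives
\begin{equation}\label{eq:recip}
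\chi_b(a)=([a],[b])_S\,\chi_a(b).
\end{equation}
Split the columns according to their class. It follows that, for any finite sets of rows and columns, the squared norms of $(\chi_b(a))$ and $(\chi_a(b))$ differ by a factor of at most $|\Omega|$. We call this \emph{duality}. In particular $\Xi(A,B)\asymp\Xi(B,A)$ and $\Theta(A,B)\asymp\Theta(B,A)$.

\begin{remark}\label{rem:transpose}
By Kummer theory, the ray class character $a\mapsto([b],[a])_S$ equals $(\epsilon_b/a)_n$ for an $S$-unit $\epsilon_b$, which is unique up to $n$-th powers. So the transposed matrix comes from the generators $\epsilon_px_p$, extended multiplicatively, and Theorem \ref{thm:asymp} applies to it too.
\end{remark}

For $x\in K^\times$, let $\eta_x$ be the primitive Hecke character with local components $(x,\cdot)_v$. Its conductor exponent at $p$ is $0$ if $n\mid\ord_px$, and $1$ otherwise. If $b$ is $n$-th power free, then $\eta_{x_b}=\chi_b$ on $I$. These characters are distinct, and have conductors of norm $O(|\rad b|)$.

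\subsection{The classical large sieve}
The large sieve over number fields \cite{Hux,Wil} states that
\[
\sum_\eta\Big|\sum_{|a|\le A}\alpha_a\eta(a)\Big|^2\ll(A+P^2)\|\alpha\|^2,
\]
where $\eta$ runs over the primitive ray class characters with conductor of norm at most $P$. Taking adjoints, we find a constant $E\ge1$ such that
\begin{equation}\label{eq:classical}
\sum_{|a|\le A}\Big|\sum_b\beta_b\chi_b(a)\Big|^2\le E(A+P^2)\|\beta\|^2
\end{equation}
whenever $\beta$ is supported on $n$-th power free $b$ with $|\rad b|\le P$.

\section{Poisson summation}

\subsection{A self-dual Dirichlet series}
We enlarge the matrix by adding rows indexed by pairs $(d,k)$. Set
\[
\chi_b(d,k):=|d|^{1/2}\one_{d\mid b}\,\chi_{b/d}(d^2k),\qquad\beta(d,k):=\sum_b\beta_b\chi_b(d,k).
\]
The original rows are those with $d=1$. For a primitive Hecke character $\xi$, let
\[
D_\xi(s;b_1,b_2):=\sum_{d,k}\frac{\xi(d^2k)\chi_{b_1}(d,k)\ol{\chi_{b_2}(d,k)}}{|d^2k|^s},
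\]
and write $D$ when $\xi$ is trivial. Let $b_1,b_2$ be $n$-th power free, and put $\chi=\eta_{x_{b_1}/x_{b_2}}$ and $y=\chi(p)|p|^{-s}$. A non-zero term of $D(s;b_1,b_2)$ has numerator $|d|\chi(d^2k)$. Hence the Euler factor at $p$ is
\begin{equation}\label{eq:euler}
\frac1{1-y}\ \text{ if }p\nmid b_1b_2,\qquad 1+\frac{|p|y^2}{1-y}=\frac{h(y)}{1-y}\ \text{ if }p\,\|\,b_1\text{ and }p\,\|\,b_2,
\end{equation}
and is $1$ otherwise. Here $h(y):=1-y+|p|y^2$. In the cases \eqref{eq:euler}, the variable $y':=\ol\chi(p)|p|^{s-1}$ satisfies $yy'=1/|p|$, and we have
\begin{equation}\label{eq:h}
h(y)=\chi(p)^2|p|^{1-2s}h(y'),\qquad h(1/|p|)=1.
\end{equation}

Fix a non-trivial character $\psi$ of $\mathbb A_K/K$ that is unramified outside $S$. One exists because $\OO_S$ is principal. Let $\gamma_v$ denote Tate's local gamma factor \cite[\S3]{Tate}, and for $\omega_1,\omega_2\in\Omega$ put
\begin{equation}\label{eq:Gamma}
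\Gamma_{\omega_1,\omega_2}(s):=(-\omega_1,\omega_2)_S^{-1}\prod_{v\in S\text{ or }v\mid\infty}\gamma_v\big(s,(\omega_1/\omega_2,\cdot)_v,\psi_v\big),
\end{equation}
where the characters at infinity are trivial. This function is holomorphic for $\Re s<1$, has polynomial growth in vertical strips there, and vanishes at $s=0$. Give $\Omega$ the uniform probability measure. Let $\mathcal K_S$ be the operator on $L^2(\Omega)$ with kernel $\Gamma_{\omega_1,\omega_2}(1-1/n)$, and define $\lambda_S:=\|\mathcal K_S\|$. Gamma factors do not vanish for $0<\Re s<1$, so $\lambda_S>0$.

\begin{lemma}[Functional equation]\label{lem:fe}
Let $g_1,g_2$ be $n$-th power free, with no prime dividing both exactly once. Let $m=\rad(g_1g_2)$, let $q$ be the product of the primes with $\ord_pg_1\ne\ord_pg_2$, and let $\xi=\eta_{x_{g_1}/x_{g_2}}$. There are functions $\theta_1,\theta_2$ of modulus one such that, for all squarefree $c_1,c_2$ coprime to $m$ and $b_i=g_ic_i$,
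\begin{align}
D(s;b_1,b_2)&=D_\xi(s;c_1,c_2)\sum_{e\mid m/q}\mu(e)\xi(e)\chi_{c_1}(e)\ol{\chi_{c_2}(e)}\,|e|^{-s},\label{eq:imprim}\\
D_\xi(s;c_1,c_2)&=\Gamma_{[b_1],[b_2]}(s)\,\theta_1(c_1)\ol{\theta_2(c_2)}\,|qc_1c_2|^{1/2-s}D_{\ol\xi}(1-s;c_2,c_1).\label{eq:fe}
\end{align}
If $g_1=g_2=1$, we may take $\theta_1=\theta_2=:\theta$.
\end{lemma}

\begin{proof}
Write $x_i=x_{b_i}$ and $\chi=\eta_{x_1/x_2}$, and let $L^S$ denote the $L$-function without its factors at $S$. As in \eqref{eq:euler},
\[
D_\xi(s;c_1,c_2)=L^S(s,\chi)\prod_{p\mid(c_1,c_2)}h(\chi(p)|p|^{-s}).
\]
Comparing Euler factors gives \eqref{eq:imprim}.

Let $w_p(x)$ be the local root number of $(x,\cdot)_p$. It is $1$ if $n\mid\ord_px$. Otherwise it is a normalized Gauss sum, and it satisfies $w_p(1/x)=(x,-1)_p\ol{w_p(x)}$ and $w_p(xx')=w_p(x)(x'/p)_n$ for units $x'$ at $p$. The functional equation of $L^S(s,\chi)$ and \eqref{eq:h} give \eqref{eq:fe}, with $\theta_1(c_1)\ol{\theta_2(c_2)}$ replaced by
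\begin{equation}\label{eq:root}
(-x_1,x_2)_S\prod_pw_p(x_1/x_2)\prod_{p\mid(c_1,c_2)}\chi(p)^2.
\end{equation}
For $p\nmid m$, the factor at $p$ in \eqref{eq:root} equals $w_p(x_1)\ol{w_p(x_2)}(-x_1,x_2)_p$. Indeed, for $(\ord_px_1,\ord_px_2)=(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$, both expressions are respectively
\[
1,\qquad w_p(x_1)\Big(\frac{x_2}p\Big)_n^{-1},\qquad\ol{w_p(x_2)}\Big(\frac{-x_1}p\Big)_n,\qquad\Big(\frac{x_1/x_2}p\Big)_n^2.
\]
By the product formula, \eqref{eq:root} is therefore
\[
\prod_{p\nmid m}w_p(x_1)\ol{w_p(x_2)}\ \prod_{p\mid m}w_p(x_1/x_2)(-x_1,x_2)_p^{-1}.
\]
For $p\mid m$, the elements $x_{c_1},x_{c_2}$ are units at $p$. So each factor in the last product is a function of $c_1$ times a function of $c_2$. For $m=1$ we get $\theta(b)=\prod_{p\mid b}w_p(x_b)$.
\end{proof}

\subsection{The summation formula}
Call $\Phi$ \emph{admissible} if it is holomorphic for $\Re s<1$ and decays rapidly in every closed vertical strip there. Put $\check\Phi(x):=\frac1{2\pi i}\int_{(\sigma)}\Phi(s)x^{s-1}\,ds$, for any $\sigma<1$. Then
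\begin{equation}\label{eq:check}
\check\Phi(x)\ll_\Phi\min(x^{-1/(2n)},x^{-4}),\qquad\int_0^\infty\check\Phi(x)x^{1/n-1}\,dx=\Phi(1-\tfrac1n).
\end{equation}

A \emph{weight} is a smooth, compactly supported function $W\ge0$ on $[0,\infty)$ that is constant near $0$. Its Mellin transform $\widetilde W$ has at most a simple pole, at $s=0$. Thus $\Phi_{\omega_1,\omega_2}:=\widetilde W\,\Gamma_{\omega_1,\omega_2}$ is admissible.

In the setting of Lemma \ref{lem:fe}, integrate $\widetilde W(s)A^sD(s;b_1,b_2)$ along $\Re s=2$ and move the contour to $\Re s=-1$. There is no pole at $s=0$, since $L^S(0,\chi)=0$ (the field is totally complex and $S\ne\emptyset$). There is a pole at $s=1$ only if $b_1=b_2$, and by \eqref{eq:h} the residue of $D$ there is at most $\kappa$. We obtain
\begin{multline}\label{eq:poisson}
\sum_{d,k}W\Big(\frac{|d^2k|}A\Big)\chi_{b_1}(d,k)\ol{\chi_{b_2}(d,k)}=\one_{b_1=b_2}O_W(A)+\sum_{e\mid m/q}\mu(e)\xi(e)\chi_{c_1}(e)\ol{\chi_{c_2}(e)}\\
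\times\frac{A\,\theta_1(c_1)\ol{\theta_2(c_2)}}{|e||qc_1c_2|^{1/2}}\sum_{d,k}\ol\xi(d^2k)\ol{\chi_{c_1}(d,k)}\chi_{c_2}(d,k)\,\check\Phi_{[b_1],[b_2]}\Big(\frac{A|d^2k|}{|eqc_1c_2|}\Big).
\end{multline}

\begin{lemma}[Separation of variables]\label{lem:sep}
Let $\Phi$ be admissible, let $\mathcal R$ be a set of pairs $(d,k)$, and let $Y,C_1,C_2,\Lambda>0$. Suppose that for $i=1,2$, all $x>0$, and all $\gamma$ supported on squarefree $c$ with $|c|\le C_i$,
\begin{equation}\label{eq:sephyp}
\sum_{(d,k)\in\mathcal R,\ |d^2k|\le xY}|\gamma(d,k)|^2\le\Lambda C_i(xY)^{1/n}(1+x)^2\|\gamma\|^2.
\end{equation}
Then for $\gamma^{(i)}$ supported on squarefree $c$ with $C_i/2<|c|\le C_i$, and any $|\xi_{d,k}|\le1$,
\[
\sum_{c_1,c_2}\frac{\ol{\gamma^{(1)}_{c_1}}\gamma^{(2)}_{c_2}}{|c_1c_2|^{1/2}}\sum_{(d,k)\in\mathcal R}\xi_{d,k}\ol{\chi_{c_1}(d,k)}\chi_{c_2}(d,k)\,\check\Phi\Big(\frac{|d^2k|C_1C_2}{Y|c_1c_2|}\Big)\ll_\Phi\Lambda Y^{1/n}\|\gamma^{(1)}\|\|\gamma^{(2)}\|.
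\]
\end{lemma}

\begin{proof}
Consider the range $2^{j-1}Y<|d^2k|\le2^jY$. Insert the integral defining $\check\Phi$, with $\sigma=1-\frac1{2n}$ if $j\le0$ and $\sigma=-3$ if $j>0$. This separates the variables. By Cauchy--Schwarz and \eqref{eq:sephyp}, the range contributes $\ll2^{j(\sigma-1+1/n)}(1+2^j)^2$ times the claimed bound. These factors are summable over $j\in\mathbb Z$.
\end{proof}

\section{The upper bound}

Let $H_0,T\ge1$, $H_1\ge0$ and $1\le X\le\infty$. We work under the hypothesis
\begin{equation}\label{eq:H}
\Theta(U,V)\le H_0U+H_1U^{1-1/n}V^{2/n}(1+V/X)\qquad\text{for }V\ge1,\ U\ge TV.
\end{equation}
The factor $1+V/X$ serves only to make some $H_1$ valid at the outset. Implied constants in this section are independent of $H_0,H_1,T,X$.

\subsection{The dual sum}

\begin{lemma}[Averaging over a second divisor]\label{lem:dual}
Assume \eqref{eq:H}. Let $Y>0$, $C\ge TY$ and $z\ge1$, and let $\gamma$ be supported on squarefree $c$ with $|c|\le C$. Then
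\[
\sum_{\substack{|d^2k|\le Y\\ \max(|d|,|k_0|)\ge z}}|\gamma(d,k)|^2\ll\Big(H_0z^{-1/n}+H_1\Big(\frac YC\Big)^{1/n}\Big(1+\frac YX\Big)\Big)CY^{1/n}\|\gamma\|^2.
\]
\end{lemma}

\begin{proof}
Fix $d$ and $u$ with $V:=Y|d|^{-2}|u|^{-n}\ge1$. Put $\alpha_c=\gamma_{dc}\chi_c(d^2u^n)$, and let $\tau_d(c)\ge1$ be the number of divisors of $c$ of norm at most $|d|$. Then
\[
|d|^{-1/2}\gamma(d,k_0u^n)=\sum_c\alpha_c\chi_c(k_0)=\sum_{|e|\le|d|}\chi_e(k_0)\sum_{|c'|\le C/|de|}\frac{\alpha_{ec'}}{\tau_d(ec')}\chi_{c'}(k_0).
\]
Apply Minkowski's inequality and then Cauchy--Schwarz to the sum over $e$. Each $c$ occurs as $ec'$ exactly $\tau_d(c)$ times, so
\begin{equation}\label{eq:second}
\sum_{|k_0|\le V}|\gamma(d,k_0u^n)|^2\le G_d\,|d|\sum_{|e|\le|d|}\Theta\Big(V,\frac C{|de|}\Big),\qquad G_d:=\sum_{c:\,d\mid c}\frac{|\gamma_c|^2}{\tau_d(c/d)}.
\end{equation}
Since $|e|\le|d|$, we have $C/|de|\ge TV$. By duality and \eqref{eq:H}, the bound in \eqref{eq:second} is therefore
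\[
\ll G_d\big(H_0C\log(2|d|)+H_1(1+Y/X)\,C^{1-1/n}Y^{2/n}|d|^{-2/n}|u|^{-2}\big).
\]

Now sum over $u$. The second term is summable. For the first, there are $\ll Y^{1/n}|d|^{-2/n}$ values of $u$, and only $\ll Y^{1/n}|d|^{-2/n}z^{-1/n}$ of them allow $|k_0|\ge z$. If instead $|d|\ge z$, we use $|d|^{-2/n}\le z^{-1/n}|d|^{-1/n}$. We obtain the claimed bound with $\|\gamma\|^2$ replaced by $\sum_d|d|^{-1/(2n)}G_d$. It remains to show that
\begin{equation}\label{eq:rank}
\sum_{d\mid c}\frac{|d|^{-1/(2n)}}{\tau_d(c/d)}\ll1
\end{equation}
uniformly for squarefree $c$. List the divisors $d_1,d_2,\dots$ of $c$ in order of increasing norm. Then $j\le\tau_{d_j}(c)\le\tau(d_j)\tau_{d_j}(c/d_j)$, and also $j\ll|d_j|$. By the divisor bound, the $j$-th term of \eqref{eq:rank} is $\ll|d_j|^{-1/(4n)}j^{-1}\ll j^{-1-1/(4n)}$.
\end{proof}

\subsection{The recursion}

\begin{prop}[Recursive estimate]\label{prop:rec}
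Assume \eqref{eq:H}, and let $B,R_0\ge1$, $A\ge TB$ and $0<\eps<1/n$. Let $\beta$ be supported on $n$-th power free $b$ with $|b|\le B$ whose squarefull part has norm at least $R_0$. Put $F:=H_0+H_1T^{-1/n}(1+B/X)$. Then
\[
\sum_{|a|\le A}|\beta(1,a)|^2\le\Big(4EA+O\big(FA^{1-1/n}B^{2/n}R_0^{-1/n+\eps}\big)\Big)\|\beta\|^2.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: one block.} Suppose first that the squarefull part $r$ of every $b$ in the support satisfies $R\le|r|<2R$ and $Q\le|\rad r|<2Q$. Here $R,Q\ge1$ are powers of two, and necessarily $Q^2<2R$. We claim that
\begin{equation}\label{eq:block}
\sum_{|a|\le A}|\beta(1,a)|^2\ll\big(A+FA^{1-1/n}B^{2/n}R^{-1/n+\eps}\big)\|\beta\|^2.
\end{equation}
Fix a weight $W\ge\one_{[0,1]}$. The left side is at most $\sum_{d,k}W(|d^2k|/A)|\beta(d,k)|^2$, which we expand. Given $b_1,b_2$ with squarefull parts $r_1,r_2$, let $m=\rad(r_1r_2)$. Write $b_i=g_ic_i$, where $g_i$ is the part of $b_i$ composed of primes dividing $m$. Then \eqref{eq:poisson} applies, and its first term contributes $O(A\|\beta\|^2)$.

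In the second term, fix $r_1,r_2$. There are at most $\tau(m)^3\ll R^\eps$ choices of $g_1,g_2,e$. Fix these as well, together with the classes $[c_i]$ and ranges $C_i/2<|c_i|\le C_i$, where $C_i=2^{-l_i}B/R$ with integers $l_i\ge0$. The variables $c_1,c_2$ now run independently, and the dual length is $Y=|eq|C_1C_2/A$. Since $|eq|\le|m|\le|r_1r_2|^{1/2}\le2R$, we have
\[
TY\le2\min(C_1,C_2)\le2B.
\]
Lemma \ref{lem:dual}, with length $xY$, $C=2(1+x)C_i$ and $z=1$, therefore gives \eqref{eq:sephyp} with $\Lambda\ll F$. Let $\beta^{(r)}$ be the restriction of $\beta$ to ideals with squarefull part $r$. By Lemma \ref{lem:sep}, these terms contribute
\[
\ll\frac{AFY^{1/n}}{|e||q|^{1/2}}\|\beta^{(r_1)}\|\|\beta^{(r_2)}\|\le FA^{1-1/n}(C_1C_2)^{1/n}|q|^{1/n-1/2}\|\beta^{(r_1)}\|\|\beta^{(r_2)}\|.
\]

Let $q_1$ be the product of the primes dividing $r_1$ but not $r_2$, and define $q_2$ symmetrically. Then $q_1q_2\mid q$ and $|q_1|\asymp|q_2|<2Q$. Summing over everything except $r_1,r_2$, we get
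\[
\ll FA^{1-1/n}(B/R)^{2/n}R^\eps\sum_{r_1,r_2}|q_1q_2|^{1/n-1/2}\|\beta^{(r_1)}\|\|\beta^{(r_2)}\|.
\]
Given $r_1$ and $q_2$, there are $O(R^\eps)$ choices of $r_2$, since it is $n$-th power free and composed of primes dividing $r_1q_2$. Also $\sum_{|q_2|<2Q}|q_2|^{2/n-1}\ll Q^{2/n}\ll R^{1/n}$. By symmetry and the AM--GM inequality, the double sum is $\ll R^{1/n+\eps}\|\beta\|^2$. This proves \eqref{eq:block} after renaming $\eps$.

\textbf{Step 2: summing the blocks.} By \eqref{eq:classical}, the columns with $|\rad b|\le A^{1/2}$ form a matrix of squared norm at most $2EA$. Divide the other columns into blocks as in Step 1, with $R>R_0/2$. A column in such a block satisfies $A^{1/2}<|\rad b|\le BR^{-1/2}$. Hence $A\le A^{1-1/n}B^{2/n}R^{-1/n}$, and the first term of \eqref{eq:block} is absorbed by the second. There are $O(\log2R)$ values of $Q$ for each $R$. The result follows from Minkowski's inequality and $(x+x')^2\le2x^2+2x'^2$.
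\end{proof}

\subsection{The contraction}

\begin{prop}[Upper bound]\label{prop:upper}
For all $A,B\ge1$ we have $\Theta(A,B)\ll\mathcal M_n(A,B)$.
\end{prop}

\begin{proof}
Take $H_0=4E$ and $X<\infty$. For $U\ge V\ge1$ we have $V^2\le XU^{1-1/n}V^{2/n}(1+V/X)$. So by \eqref{eq:classical}, the hypothesis \eqref{eq:H} holds with $H_1=EX$. Let $H_1\ge 0$ be the least value for which it holds. Proposition \ref{prop:rec} with $R_0=1$ gives
\[
H_1\le E'(H_0+H_1T^{-1/n}),
\]
where $E'\ge1$ is independent of $T$ and $X$. Choose $T=(2E')^n$. Then $H_1\le2E'H_0$, and we may let $X\to\infty$. Since $\Theta(A,B)\le\Theta(TA,B)$, we obtain $\Theta(A,B)\ll A+A^{1-1/n}B^{2/n}$ for $A\ge B$. Duality gives the remaining range.
\end{proof}

From now on we use Lemma \ref{lem:dual} and Proposition \ref{prop:rec} with $T=1$, $X=\infty$ and $H_0,H_1\ll1$.

\section{The asymptotic formulas}

Throughout this section $A\ge B$, and $\beta$ is supported on squarefree $b$ with $|b|\le B$. Put
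\[
t:=A/B,\qquad Y:=B^2/A,\qquad L:=A^{1-1/n}B^{2/n}=AY^{1/n}.
\]
For $z\ge2$, let $\mathcal R_z$ be the set of pairs $(d,k)$ such that $p\nmid d$ and $p^2\nmid k$ for all $|p|\le z$. It contains $(1,a)$ for every squarefree $a$. For a weight $W$, define
\[
\mathcal Q_z(\beta):=\sum_{(d,k)\in\mathcal R_z}W\Big(\frac{|d^2k|}A\Big)|\beta(d,k)|^2.
\]

\subsection{The extra rows}

\begin{lemma}[Rows that are not squarefree]\label{lem:extra}
As $t,Y\to\infty$, the pairs $(d,k)\in\mathcal R_z$ with $|d^2k|\le A$, other than those with $d=1$ and $k$ squarefree, satisfy
\[
\sum|\beta(d,k)|^2\ll\big(z^{-1/(4n)}+o(1)\big)LB\|\beta\|_\infty^2.
\]
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:upper} repeatedly. Note that $\|\beta\|^2\ll B\|\beta\|_\infty^2$. Each of $A$, $A^{1/n}B$ and $A^{2/n}B^{1-1/n}$ is at most $L$, and the first two are $o(L)$.

\emph{Rows with $d\ne1$.} Here $|d|>z$. For fixed $d$,
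\[
\sum_{|u|^n\le A/|d|^2}\Theta\Big(\frac A{|d|^2|u|^n},\frac B{|d|}\Big)\ll\frac{A+L}{|d|^2}+\frac{A^{1/n}B}{|d|^{1+2/n}}+\frac{A^{2/n}B^{1-1/n}}{|d|^{1+3/n}}\ll\frac L{|d|^{1+2/n}}.
\]
Since $|d|\sum_{d\mid b}|\beta_b|^2\ll B\|\beta\|_\infty^2$, these rows contribute $\ll z^{-2/n}LB\|\beta\|_\infty^2$.

\emph{Rows with $d=1$ and $u\ne1$.} Here $|u|>z$, so these rows form a matrix of squared norm at most $\sum_{|u|>z}\Theta(A/|u|^n,B)\ll L/z+A^{1/n}B$.

The remaining rows have $d=1$ and $k$ free of $n$-th powers, with squarefull part $r$ of norm greater than $z$. Let $R_0=t^{2+1/n}$ if $t\le Y$, and $R_0=t^2$ otherwise.

\emph{Rows with $|r|\le R_0$.} The squared norm is at most
\[
\sum_{z<|r|\le R_0}\Theta(A/|r|,B)\ll\sum_{z<|r|\le R_0}\big(L|r|^{-1+1/n}+Lt^{-1+3/n}|r|^{-2/n}+B\big),
\]
where $r$ is squarefull. We have $t\ge|r|^{n/(2n+1)}$ and $\frac2n+\frac{n-3}{2n+1}>\frac12+\frac1{4n}$. So the sum is $\ll Lz^{-1/(4n)}+R_0^{1/2}B$. Moreover $R_0^{1/2}B\le AY^{1/(2n)}=o(L)$.

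\emph{Rows with $|r|>R_0$.} If $t\le Y$, use duality and Proposition \ref{prop:rec} with both lengths equal to $A$. For small $\eps$, the squared norm is
\[
\ll A+A^{1+1/n}R_0^{-1/n+\eps}=A+Lt^{2/n}R_0^{-1/n+\eps}=o(L).
\]
If $t>Y$, then $k'=k/r$ satisfies $|k'|\le A/t^2=Y$. For fixed $k'$ we have $|\rad r|^2\le A/|k'|$, so duality and \eqref{eq:classical} give the bound $O(B+A/|k'|)$. Summing over $k'$ gives $O(BY+A\log2Y)$. This is $o(L)$, because $BY\le A$.
\end{proof}

\subsection{The dual form}
Define the \emph{type} of a squarefree $b$ at $p$ to be
\[
(i,\zeta)=\big(\ord_pb,\ \chi_{b/p^i}(p)\big)\in\mathcal T_p:=\{0,1\}\times\mu_n.
\]
Give the point $(i,\zeta)$ the mass $(1-|p|^{-1})|p|^{-i}/n$. The $z$-type of $b$ consists of $[b]$ and the types at all $|p|\le z$. It lies in $\Omega\times\prod_{|p|\le z}\mathcal T_p$, and we write $\nu$ for the product measure on this space. For each $z$-type $\tau$,
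\begin{equation}\label{eq:equi}
\#\{b\text{ squarefree of $z$-type }\tau:\ |b|\le x\}\sim\kappa x\,\nu(\tau)\prod_{|p|>z}(1-|p|^{-2})\qquad(x\to\infty).
\end{equation}
To see this, remove from $b$ its prime factors of norm at most $z$, and use orthogonality of the characters $b\mapsto\phi([b])\prod_{|p|\le z}\chi_b(p)^{j_p}$, with $\phi$ a character of $\Omega$. By \eqref{eq:recip} these are Hecke characters, ramified at $p$ unless $n\mid j_p$. So only one of them is trivial.

The Dirichlet series attached to $\mathcal Q_z$ differs from $D(s;b_1,b_2)$ only at the primes $|p|\le z$. There its Euler factor is $1+y$ if $p\nmid b_1b_2$, and $1$ otherwise. Apply \eqref{eq:fe} with $g_1=g_2=1$, and collect the factors at these primes. By \eqref{eq:euler} and \eqref{eq:h}, the factor at $p$ is
\[
M_p(s)=\frac{1-y^2}{1-y'}\ \ (i_1=i_2=0),\qquad M_p(s)=\frac{|p|y'^2-y'}{1-y'}\ \ (i_1=i_2=1),
\]
and $M_p(s)=1$ if $i_1\ne i_2$. Here $(i_1,\zeta_1)$ and $(i_2,\zeta_2)$ are the types of $b_1$ and $b_2$ at $p$, and $\chi(p)=\zeta_1/\zeta_2$ when $i_1=i_2$. The function $\Phi:=\Phi_{[b_1],[b_2]}\prod_{|p|\le z}M_p$ is admissible and depends only on the $z$-types of $b_1,b_2$. Put $\gamma_b=\ol{\beta_b\theta(b)}$. The contour shift that gave \eqref{eq:poisson} now gives
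\begin{equation}\label{eq:Qdual}
\mathcal Q_z(\beta)=\kappa\widetilde W(1)A\sum_b\delta_z(b)|\beta_b|^2+\sum_{b_1,b_2}\ol{\gamma_{b_1}}\gamma_{b_2}\mathcal K(b_1,b_2),
\end{equation}
where $0\le\delta_z(b)\le\prod_{|p|\le z}(1-|p|^{-2})$ and
\begin{equation}\label{eq:K}
\mathcal K(b_1,b_2):=\frac A{|b_1b_2|^{1/2}}\sum_{\substack{d,k\\ p\mid dk\Rightarrow|p|>z}}\ol{\chi_{b_1}(d,k)}\chi_{b_2}(d,k)\,\check\Phi\Big(\frac{A|d^2k|}{|b_1b_2|}\Big).
\end{equation}

Split the $b_i$ by $z$-type and into dyadic ranges with endpoints $C_i\le B$. Apply Lemma \ref{lem:sep} with dual length $C_1C_2/A\le C_i/t$, verifying \eqref{eq:sephyp} by Lemma \ref{lem:dual} with $C=(1+x)C_i$. Summing over the ranges, we find that for $z_1\ge1$,
\begin{equation}\label{eq:tail}
\begin{gathered}
\text{any set of pairs $(d,k)$ with $\max(|d|,|k_0|)\ge z_1$ contributes to \eqref{eq:K}}\\
\text{a matrix of norm }O_{z,W}\big((z_1^{-1/n}+t^{-1/n})L\big).
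\end{gathered}
\end{equation}

\begin{prop}[The limiting form]\label{prop:limit}
Fix $0<\delta<1$, a non-zero weight $W$, and a large $z$. Put
\[
\mathfrak C(W,\delta):=\tfrac12\kappa^2\,\widetilde W(1-\tfrac1n)(1-\delta^{2/n})\,\lambda_S\prod_p\lambda_p.
\]
As $t,Y\to\infty$, every $\beta$ supported on squarefree $b$ with $\delta B<|b|\le B$ satisfies
\[
\mathcal Q_z(\beta)\le\big(\mathfrak C(W,\delta)+O(1/z)+o(1)\big)L\|\beta\|^2.
\]
Equality holds for some such $\beta\ne0$ with $B\|\beta\|_\infty^2\ll\|\beta\|^2$. The implied constants may depend on $W$ and $\delta$, but not on $z$.
\end{prop}

\begin{proof}
\textbf{Step 1: reduction to finitely many primes.} The first term in \eqref{eq:Qdual} is $o(L\|\beta\|^2)$. Fix $z_2>z_1>z$. By \eqref{eq:tail}, we may discard from \eqref{eq:K} the terms in which $dk_0$ has a prime factor of norm greater than $z_1$. The cost in norm is $O_z(z_1^{-1/n}L)+o(L)$, and finitely many pairs $(d,k_0)$ remain.

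We have $\chi_b(d,k_0u^n)=\chi_b(d,k_0)\one_{(u,b/d)=1}$. Drop this coprimality condition at the primes $|p|>z_2$. By \eqref{eq:check}, the entry at $(b_1,b_2)$ changes by
\[
\ll_{z_1}\frac LB\sum_{p\mid b_1b_2,\ |p|>z_2}\frac1{|p|}.
\]
The matrix of these changes has Hilbert--Schmidt norm $O_{z_1}(L/z_2)$.

Now $u$ is only required to be coprime to a set $\mathcal P$ of primes of norm at most $z_2$. The quantity $Y'=|b_1b_2|/(A|d^2k_0|)$ tends to infinity uniformly, so \eqref{eq:check} gives
\[
\sum_u\check\Phi\Big(\frac{|u|^n}{Y'}\Big)=\Big(\frac\kappa n\,\Phi(1-\tfrac1n)\prod_{p\in\mathcal P}\big(1-|p|^{-1}\big)+o(1)\Big)Y'^{1/n}.
\]
The errors contribute $o(L/B)$ to each entry, hence $o(L)$ to the norm. The sum over $(d,k_0)$ factors over primes, and we are left with the matrix
\begin{equation}\label{eq:model}
\frac\kappa n\widetilde W(1-\tfrac1n)A^{1-1/n}|b_1b_2|^{1/n-1/2}\,\Gamma_{[b_1],[b_2]}(1-\tfrac1n)\prod_{|p|\le z_2}\mathcal K_p.
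\end{equation}
Here $\mathcal K_p$ depends only on the types at $p$. Write $P=|p|$ and $y'=(\zeta_2/\zeta_1)P^{-1/n}$, so that $y'^n=1/P$. If $i_1\ne i_2$, then $\mathcal K_p=1-P^{-1}$. Otherwise $\mathcal K_p$ is given by the following table, whose first row is $(1-P^{-1})M_p(1-1/n)$.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c}
&i_1=i_2=0&i_1=i_2=1\\ \hline
P\le z&(1-P^{-2})\sum\limits_{j=0}^{n-3}y'^j+(1-P^{-1})\sum\limits_{j=n-2}^{n-1}y'^j&(1-P^{-1})\Big(1+P\sum\limits_{j=2}^{n-1}y'^j\Big)\\
z<P\le z_1&\sum_{j=0}^{n-1}y'^j&1-P^{-1}+P\sum_{j=2}^{n+1}y'^j\\
z_1<P\le z_2&1&1-P^{-1}
\end{array}
\]

\textbf{Step 2: the local operators.} Regard $\mathcal K_p$ as an operator on $L^2(\mathcal T_p)$, and decompose it according to the characters of $\mu_n$. The trivial character gives a $2\times2$ block. Every other character gives two eigenvalues, which can be read from the table.

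For $P\le z$, the block in an orthonormal basis is
\[
(1-P^{-1})^2\begin{pmatrix}1+P^{-1}&P^{-1/2}\\P^{-1/2}&P^{-1}\end{pmatrix}=(1-P^{-1})^2\begin{pmatrix}1&P^{-1/2}\\P^{-1/2}&0\end{pmatrix}^2.
\]
Its largest eigenvalue is $\lambda_p$, with eigenfunction $(i,\zeta)\mapsto\rho_p^{-i}$. The eigenvalues from the other characters are non-negative and smaller than the top left entry of the block. Hence $\|\mathcal K_p\|=\lambda_p$.

For $P>z$, the block is
\[
(1-P^{-1})\begin{pmatrix}1&(1-P^{-1})P^{-1/2}\\(1-P^{-1})P^{-1/2}&O(P^{-1})\end{pmatrix},
\]
and the other eigenvalues lie in $[0,P^{-1/n}]$. So the norm of $\mathcal K_p$ is $1+O(P^{-2})$, and so is its Rayleigh quotient at the constant function.

\textbf{Step 3: the norm.} The matrix \eqref{eq:model} vanishes on the orthogonal complement of the sequences $\gamma_b=|b|^{1/n-1/2}f(\tau(b))$, where $\tau(b)$ is the $z_2$-type and $f$ is arbitrary. By \eqref{eq:equi}, the sum of $|b|^{2/n-1}$ over our $b$ of type $\tau$ is asymptotic to
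\[
\frac{n\kappa}2(1-\delta^{2/n})B^{2/n}\,\nu(\tau)\prod_{|p|>z_2}(1-|p|^{-2}).
\]
Hence, on these sequences, $L^{-1}$ times \eqref{eq:model} converges to the operator
\begin{equation}\label{eq:tensor}
\tfrac12\kappa^2\,\widetilde W(1-\tfrac1n)(1-\delta^{2/n})\prod_{|p|>z_2}(1-|p|^{-2})\cdot\mathcal K_S\otimes\bigotimes_{|p|\le z_2}\mathcal K_p
\end{equation}
acting on $f$. By Step 2, its norm is $\mathfrak C(W,\delta)+O(1/z)$. Letting $z_2\to\infty$ and then $z_1\to\infty$ proves the inequality.

For the case of equality, let $0\ne\phi\in L^2(\Omega)$ and take
\[
\gamma_b=|b|^{1/n-1/2}\phi([b])\prod_{p\mid b,\ |p|\le z}\rho_p^{-1}\qquad(b\text{ squarefree},\ \delta B<|b|\le B).
\]
This sequence is independent of $z_1$ and $z_2$. By Step 2 and \eqref{eq:tensor},
\[
\frac{\mathcal Q_z(\beta)}{L\|\beta\|^2}=\mathfrak C(W,\delta)\frac{\langle\mathcal K_S\phi,\phi\rangle}{\lambda_S\|\phi\|^2}+O(1/z)+o(1).
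\]
The left side is non-negative, and $z$ and $\phi$ are arbitrary. So $\mathcal K_S$ is positive semidefinite, and we may choose $\phi$ to be an eigenvector with eigenvalue $\lambda_S$. Finally, $\rho_p=1+O(1/|p|)$ and \eqref{eq:equi} give $\|\gamma\|^2\gg B^{2/n}$ for large $B$, with a constant independent of $z$. Since $\rho_p\ge1$, we also have $\|\gamma\|_\infty^2\ll B^{2/n-1}$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:asymp}]
(i) Let $\Xi^\delta$ be the squared norm with the columns restricted to $\delta B<|b|\le B$. By Proposition \ref{prop:upper},
\[
\Xi^\delta\le\Xi(A,B)\le\Xi^\delta+\Xi(A,\delta B)\le\Xi^\delta+O(A+\delta^{2/n}L).
\]
For $W\ge\one_{[0,1]}$, Proposition \ref{prop:limit} with $z\to\infty$ gives $\limsup\Xi^\delta/L\le\mathfrak C(W,\delta)$. For $W\le\one_{[0,1]}$, take the extremal $\beta$ of that proposition and remove the extra rows by Lemma \ref{lem:extra}. Letting $z\to\infty$ gives $\liminf\Xi^\delta/L\ge\mathfrak C(W,\delta)$. As $W$ approaches $\one_{[0,1]}$ we have $\widetilde W(1-1/n)\to n/(n-1)$. Now let $\delta\to0$.

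(ii) Here $L=o(A)$. Take $W\ge\one_{[0,1]}$, and apply \eqref{eq:Qdual} and \eqref{eq:tail} with $z_1=1$. This gives
\[
\Xi(A,B)\le\kappa\widetilde W(1)A\prod_{|p|\le z}(1-|p|^{-2})+O_{z,W}(L).
\]
Let $z\to\infty$ and $\widetilde W(1)\to1$. The column $b=1$ gives the matching lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
The upper bound is Proposition \ref{prop:upper}. For the lower bound, duality lets us assume $A\ge B$, so that $\mathcal M_n(A,B)\asymp A+L$. The column $b=1$ gives $\Xi(A,B)\gg A$.

By Theorem \ref{thm:asymp}(i), there is a constant $T_1\ge1$ such that $\Xi(A,B)\gg L$ whenever $A/B\ge T_1$ and $B^2/A\ge T_1$. If $B^2/A\ge T_1^3$, this applies to the pair $(A,B/T_1)$, and gives $\Xi(A,B)\ge\Xi(A,B/T_1)\gg L$. Otherwise $L\ll A$, and we are already done.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
The symmetry is cubic reciprocity. We have $\kappa=2\pi/(9\sqrt3)$, so it remains to compute $\lambda_S$. Put $\varpi=\sqrt{-3}$, and take the standard $\psi$, defined through the trace. The archimedean gamma factor at $s=2/3$ is $\gamma_0:=(2\pi)^{1/3}\Gamma(1/3)/\Gamma(2/3)$.

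The group $\Omega=(1+3\OO_\varpi)/(1+9\OO_\varpi)$ has order $9$, and the Hilbert symbol is trivial on it. So $\omega\mapsto\eta=(\omega,\cdot)_\varpi$ identifies $\Omega$ with the group of cubic characters of $K_\varpi^\times$ that are trivial on $1+3\OO_\varpi$. Three of these are unramified. For them, with $\zeta=\eta(\varpi)$,
\[
\gamma_\varpi(\tfrac23,\eta,\psi_\varpi)=3^{-1/6}\zeta\,\frac{1-3^{-2/3}\zeta}{1-3^{-1/3}\ol\zeta}=3^{-1/2}+3^{-1/6}\zeta.
\]
The other six have conductor $(3)$. Their root number is
\[
\frac13\sum_{x\in\{\pm1,\pm\zeta_3,\pm\zeta_3^2\}}\ol\eta(x)\psi_\varpi(x/\varpi^3)=\frac{2-\eta(\zeta_3)-\ol\eta(\zeta_3)}3=1,
\]
so their gamma factor is $27^{-1/6}=3^{-1/2}$. Thus $\mathcal K_S$ is a convolution operator whose non-zero eigenvalues are $3^{-1/2}\gamma_0$ and $3^{-7/6}\gamma_0$. By the reflection formula,
\[
\lambda_S=\frac{\gamma_0}{\sqrt3}=3\Big(\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}\Big)^2.
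\]
Inserting this into Theorem \ref{thm:asymp}(i) completes the proof.
\end{proof}

\end{document}
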